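# A short self-contained proof of rapid mixing for list edge-colorings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abdolazimi, Liu and Oveis Gharan bounded the spectral gap, mixing time and log-Sobolev constants of the Glauber dynamics for list edge-colorings with $(4/3+4\epsilon)\Delta$ extra colors. We give an elementary proof of their whole theorem. We start from a sum-of-squares identity of Haqi and of Li and Oveis Gharan, and use Cauchy–Schwarz to obtain a Poincaré inequality with constant $1+O(1/\Delta)$. This constant is close enough to $1$ that entropy can be controlled by direct induction on the number of edges. No trickle-down theorem, local-to-global theorem, block dynamics or coupling is needed. The proof also gives more: on $m$ edges the mixing time is $O(m\log m)$, with a constant independent of the degree and of the lists.

## 1. Introduction

Let $G=(V,E)$ be a simple graph with $n$ vertices, $m\ge1$ edges and maximum degree $\Delta$. Distinct edges are *neighbors*, written $e\sim g$, if they share an endpoint. Let $d(e)\le 2\Delta-2$ be the number of neighbors of $e$. Each edge has a finite list $L(e)$ of colors. Put
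$$b_e=|L(e)|-d(e),\qquad q=\max_e|L(e)|,\qquad d_{\max}=\max_e d(e).$$
We always assume $b_e\ge2$. Let $\mu$ be the uniform distribution on the set $\Omega$ of proper list edge-colorings. Expectations, covariances, inner products and norms refer to $\mu$ unless stated otherwise. Logarithms are natural.

Let $P_e$ resample the color of $e$ uniformly among the colors of $L(e)$ not used by its neighbors. Both $P_e$ and $Q_e=I-P_e$ are orthogonal projections. The *Glauber dynamics* is $P=\frac1m\sum_eP_e$, and its Dirichlet form is $\mathcal E(f,f')=\frac1m\sum_e\langle f,Q_ef'\rangle$. Its spectral gap and its modified and standard log-Sobolev constants are
$$\operatorname{gap}=\inf_f\frac{\mathcal E(f,f)}{\operatorname{Var}f},\qquad 
\rho=\inf_{f>0}\frac{\mathcal E(f,\log f)}{\operatorname{Ent}f},\qquad 
\kappa=\inf_{f\ge0}\frac{\mathcal E(\sqrt f,\sqrt f)}{\operatorname{Ent}f}.$$
Here $f$ is nonconstant and $\operatorname{Ent}f=\mathbb E[f\log (f/\mathbb Ef)]$. The mixing time $t_{\rm mix}$ is the time needed to reach total variation distance $1/4$ from the worst starting state.

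**Theorem A** ([ALO, Theorem 1.1]). *Let $0<\epsilon\le\frac1{10}$ and $\frac{\log^2\Delta}{\Delta}\le\frac{\epsilon^3}{15}$. Suppose $b_e\ge(\frac43+4\epsilon)\Delta$ for all $e$. Then $\operatorname{gap}=\Omega(n^{-O(1/\epsilon)})$ and $t_{\rm mix}=O(n^{O(1/\epsilon)})$. If $\Delta=O(1)$, then $\rho$ and $\kappa$ are $\Omega_{\epsilon,\Delta}(1/n)$.*

The assertion about $\kappa$ has to be read with bounded lists, since $\kappa\le 1/(m\log q)$ always holds (Section 4). We determine $\kappa$ up to an absolute constant for every $q$, and prove all the other assertions uniformly in $q$.

### Previous work

The proof in [ALO] constructs a matrix bound for every partial coloring and applies a matrix trickle-down theorem. It then invokes local-to-global theorems, including those of [CLV, BCCPSV] for the log-Sobolev constants. Wang, Zhang and Zhang [WZZ] refined this method to $q\ge d_{\max}+O(d_{\max}/\log d_{\max})$. Chen, Wang, Zhang and Zhang [CWZZ] proved coupling independence for $b_e\ge(1+\epsilon)\Delta+1$.

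The simplest previous approach we know is due independently to Haqi [Haq] and to Li and Oveis Gharan [LO]. It uses the discrete Bochner method [BCDP].

- Li and Oveis Gharan obtain $O(m^2)$ mixing whenever all $b_e\ge5$.
- For a common palette of $q\ge d_{\max}+5$ colors, Haqi obtains $\operatorname{gap}\ge(q-d_{\max}-4)/(qm)$ and $\rho=\Omega_{\Delta,q}(1/m)$. He also obtains $t_{\rm mix}\le \exp(\exp(O(\Delta)))\,m\log (2m)$, and leaves the optimal dependence on $\Delta$ open.

More elaborate Bochner arguments give spectral gaps for vertex colorings of general graphs [LO, Yan].

On this route the spectral gap has a short proof, but the entropy bounds do not. Haqi obtains them from spectral independence [AJKPV] and the theorem of Chen, Liu and Vigoda [CLV]. The proof of that theorem combines local-to-global entropy contraction on simplicial complexes, block factorization, a percolation estimate for the components of a random block, and a separate bound inside each component.

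### Results

Write $D(\cdot\|\cdot)$ for relative entropy.

**Theorem 1 (variance).** *If $b_e\ge5$ for all $e$, then every $f:\Omega\to\mathbb R$ satisfies*
$$\operatorname{Var}f\le\sum_e\frac{b_e}{b_e-4}\,\|Q_ef\|^2 .$$

**Theorem 2 (entropy).** *Let $\alpha>0$, $R=(1+\alpha)\exp(\alpha)$ and $\beta\ge(40R)^2$. Suppose that*
$$b_e\ge\beta\quad\text{and}\quad d(e)\le\alpha(\beta-1)\qquad\text{for all }e.\tag{H}$$
*Then, with $C=(40R)^5$, every distribution $\nu$ on $\Omega$ satisfies*
$$D(\nu\|\mu)\le C\sum_eD(\nu\|\nu P_e).$$

**Corollary 3.** *Under the hypotheses of Theorem A, and also whenever all $b_e\ge\max(\Delta,10^6)$,*
$$\operatorname{gap}=\Omega\Big(\frac1m\Big),\qquad\rho=\Omega\Big(\frac1m\Big),\qquad\kappa=\Theta\Big(\frac1{m\log q}\Big),\qquad t_{\rm mix}=O(m\log (2m)),$$
*with absolute constants. For any $\delta>0$, the same holds with constants depending only on $\delta$ if all $b_e\ge\delta\Delta$ and $\Delta\ge\Delta_0(\delta)$.*

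Since $m\le n\Delta/2\le n^2$, Corollary 3 contains Theorem A.

### What is new

We keep the short computation of [Haq, LO], which is inequality (1) below, and reprove it. The simplification is in everything after it, and rests on two points.

1. **A sharper use of (1).** Comparing Dirichlet forms, as in [Haq], loses a constant factor in our range. One application of Cauchy–Schwarz avoids this loss. It bounds the correlations between edges by $O(1/\Delta)$ in place of $O(1)$.
2. **A direct induction for entropy.** With correlations this small, one can reveal one edge at a time. The whole Chen–Liu–Vigoda theorem is replaced by two short lemmas.

To our knowledge, the degree-free bounds on $\rho$, $\kappa$ and $t_{\rm mix}$ are also new. They settle the dependence on $\Delta$ in Haqi's mixing bound when the surplus is at least $\delta\Delta$. Theorem 2 does not reach his surplus of five colors, which Theorem A does not require.

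We use only textbook facts: the chain rule, convexity and data processing for relative entropy, Pinsker's inequality, tensorization for product measures, and the log-Sobolev constant of a complete graph.

## 2. Variance

**Proof of Theorem 1.** Let $A_e(\sigma)$ be the set of colors in $L(e)$ not used by the neighbors of $e$ in $\sigma$. Its size $a_e(\sigma)$ is at least $b_e$ and does not depend on $\sigma_e$. Let $\sigma^{e\to c}$ denote $\sigma$ with $e$ recolored $c$. For $u:\Omega\to\mathbb R$, put
$$u_{e,c}(\sigma)=\begin{cases}u(\sigma)-u(\sigma^{e\to c})&\text{if }c\in A_e(\sigma),\\0&\text{otherwise,}\end{cases}
\qquad U_e=\sum_cu_{e,c}=a_eQ_eu .$$

*Step 1 ([Haq, LO]).* We show that
$$\Big\|\sum_eU_e\Big\|^2\ \ge\ \sum_e\Big(1-\frac4{b_e}\Big)\|U_e\|^2. \tag{1}$$

Fix $e\ne g$. Then $|\Omega|\langle U_e,U_g\rangle$ is the sum of $u_{e,c}(\sigma)u_{g,c'}(\sigma)$ over all triples $(\sigma,c,c')$ with $c\in A_e(\sigma)\setminus\{\sigma_e\}$ and $c'\in A_g(\sigma)\setminus\{\sigma_g\}$.

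Unless $e\sim g$ and $c=c'$, giving $(e,g)$ any pair of colors in $\{\sigma_e,c\}\times\{\sigma_g,c'\}$ keeps $\sigma$ proper. Each such rectangle of four proper colorings arises from exactly four triples, one per corner. If $u$ takes the values $w,x,y,z$ around the rectangle, these triples contribute
$$(w-x)(w-z)+(x-y)(x-w)+(y-z)(y-x)+(z-w)(z-y)=(w-x+y-z)^2\ge0 .$$
Discard all rectangles and sum over ordered pairs $(e,g)$. Every edge has two endpoints, and neighbors share exactly one. Hence
$$\sum_{e\ne g}\langle U_e,U_g\rangle\ \ge\ \sum_c\sum_{e\sim g}\langle u_{e,c},u_{g,c}\rangle
=\sum_c\sum_{v\in V}\Big\|\sum_{e\ni v}u_{e,c}\Big\|^2-2\sum_{e,c}\|u_{e,c}\|^2 .$$
The mean squared difference of two independent copies of a random variable is twice its variance. Conditioning on the colors outside $e$ therefore gives
$$\sum_c\|u_{e,c}\|^2=2\,\mathbb E\big[a_e(Q_eu)^2\big]\le\frac2{b_e}\|U_e\|^2 .$$
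This proves (1).

*Step 2.* The map $u\mapsto\sum_eU_e$ is the Laplacian of the graph on $\Omega$ that joins colorings differing on one edge. This graph is connected. Indeed, suppose $\sigma_e\ne\tau_e$. In $\sigma$, move each neighbor of $e$ colored $\tau_e$ to another available color, and then give $e$ the color $\tau_e$. Those neighbors already disagreed with $\tau$, so the number of disagreements drops.

Thus every $f$ of mean zero equals $\sum_eU_e$ for some $u$. Since $Q_eU_e=U_e$, Cauchy–Schwarz and (1) give
$$\begin{aligned}\|f\|^2=\sum_e\langle Q_ef,U_e\rangle
&\le\Big(\sum_e\frac{b_e}{b_e-4}\|Q_ef\|^2\Big)^{1/2}\Big(\sum_e\frac{b_e-4}{b_e}\|U_e\|^2\Big)^{1/2}\\
&\le\Big(\sum_e\frac{b_e}{b_e-4}\|Q_ef\|^2\Big)^{1/2}\|f\|.\qquad\blacksquare\end{aligned}$$

Step 2 is the duality argument of Hörmander's $L^2$ method [Hör].

As in [AJKPV], we now apply Theorem 1 to a sum $\sum_ef_e$, where $f_e$ depends only on $\sigma_e$. We have $Q_ef_g=0$ for $g\ne e$, and $\|Q_ef_e\|^2\le\operatorname{Var}f_e$. Subtracting $\sum_e\operatorname{Var}f_e$ from both sides gives
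$$\sum_{e\ne g}\operatorname{Cov}(f_e,f_g)\le\sum_e\frac4{b_e-4}\operatorname{Var}f_e, \tag{2}$$
where the left sum is over ordered pairs.

## 3. Entropy

Assume (H) throughout this section. Write $\nu_e$ and $\nu_{eg}$ for the marginals of $\nu$ on one and two edges, and similarly for other distributions. Write $\sigma_{-e}$ for the colors outside $e$. Define
$$f_e=\frac{\nu_e}{\mu_e},\qquad k_e=D(\nu_e\|\mu_e),\qquad 
h_e=D(\nu\|\nu P_e)=\mathbb E_{\sigma\sim\nu}\log\frac{\nu(\sigma_e\mid\sigma_{-e})}{\mu(\sigma_e\mid\sigma_{-e})}.$$
So $k_e$ is the relative entropy at $e$ when nothing else is revealed, and $h_e$ is the relative entropy at $e$ when everything else is revealed. The plan is to find an edge with $k_e\le Ch_e$, reveal its color, and repeat. Revealing one site at a time goes back to Lu and Yau [LY].

Set
$$\theta=\frac{20R}{\sqrt\beta}\le\frac12,\qquad\lambda=\frac{10R}{\log\beta}.$$

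### 3.1 One edge

**Lemma 4.** *For every edge $e$,*
$$\frac4{b_e-4}\operatorname{Var}f_e\le\theta k_e+\lambda h_e .$$

**Proof.** Fix $c\in L(e)$. Under $\mu$, given the colors of any other edges, an edge has color $c$ with probability at most $1/\beta$. So with probability at least $(1-1/\beta)^{d(e)}\ge\exp(-\alpha)$, no neighbor of $e$ has color $c$. Given this event, $e$ has color $c$ with probability at least $1/|L(e)|\ge1/((1+\alpha)b_e)$. Hence $\mu_e(c)\ge1/(Rb_e)$.

Let $\tilde f_e=(\nu P_e)_e/\mu_e$. Since $(\nu P_e)_e(c)\le1/b_e$, we obtain
$$f_e\le Rb_e,\qquad\tilde f_e\le R .$$

Let $\varphi(x,y)=x\log(x/y)-x+y$, with $\varphi(0,y)=y$. Applying $\log t\le t-1$ to $t=\sqrt{y/x}$ gives $\varphi(x,y)\ge(\sqrt x-\sqrt y)^2$. By definition and by data processing,
$$\mathbb E\,\varphi(f_e,1)=k_e,\qquad \mathbb E\,\varphi(f_e,\tilde f_e)=D\big(\nu_e\,\|\,(\nu P_e)_e\big)\le h_e. \tag{3}$$

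Put $x=f_e(c)$ and $y=\tilde f_e(c)$, and note that $y>0$ whenever $x>0$. There are two cases.

- If $x\le3R\sqrt\beta$, then, since $R\sqrt\beta\ge40$,
$$(x-1)^2=(\sqrt x+1)^2(\sqrt x-1)^2\le4R\sqrt\beta\;\varphi(x,1).$$
- If $x>3R\sqrt\beta$, then $x/y>3\sqrt\beta$, so $\varphi(x,y)\ge\frac x2\log\beta$. Thus
$$(x-1)^2\le Rb_e\,x\le\frac{2Rb_e}{\log\beta}\,\varphi(x,y).$$

Averaging over $c\sim\mu_e$ gives
$$\operatorname{Var}f_e\le4R\sqrt\beta\,k_e+\frac{2Rb_e}{\log\beta}\,h_e.$$
Multiply by $4/(b_e-4)\le5/b_e$ and use $b_e\ge\beta$. $\blacksquare$

### 3.2 Revealing an edge

Fix an edge $g$ and a color $c$ with $\nu_g(c)>0$. Condition both $\nu$ and $\mu$ on $\sigma_g=c$. Then $\mu$ becomes the uniform distribution on the colorings of $G-g$, with $c$ removed from the lists of the neighbors of $g$. Each of these edges loses one neighbor and at most one color. So (H) still holds, with the same $\alpha$ and $\beta$.

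Now average the quantities of this smaller instance over $c\sim\nu_g$. For $e\ne g$:

- $h_e$ averages to $h_e$, by its defining formula;
- $k_e$ averages to $k_{e|g}:=D(\nu_{eg}\|\mu_{eg})-k_g$, by the chain rule;
- $D(\nu\|\mu)$ averages to $D(\nu\|\mu)-k_g$, by the chain rule.

Let $f_{eg}=\nu_{eg}/\mu_{eg}$. As in [CGM, CLV], the inequality $\log t\le t-1$ gives
$$k_e-k_{e|g}=\mathbb E_\nu\log\frac{f_ef_g}{f_{eg}}\le\mathbb E_\mu[f_ef_g]-1=\operatorname{Cov}(f_e,f_g). \tag{4}$$
Sum (4) over ordered pairs, then apply (2) and Lemma 4:
$$(m-1-\theta)\sum_ek_e\ \le\ \sum_g\sum_{e\ne g}k_{e|g}+\lambda\sum_eh_e. \tag{5}$$

### 3.3 The induction

The errors $\theta$ and $\lambda$ in (5) will be paid for by the drop in $d(e)$ when a neighbor of $e$ is revealed. (Degree-dependent weights also appear in the matrix bounds of [ALO].) Define
$$\gamma_0=1,\qquad(d-\theta)\gamma_d=d\,\gamma_{d-1}+\lambda\quad(d\ge1). \tag{6}$$

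**Lemma 5.** *For every instance satisfying (H) and every $\nu$,*
$$\sum_ek_e\le\sum_e\gamma_{d(e)}h_e .$$

**Proof.** Induct on $m$, the case $m=0$ being trivial. Reveal an edge $g$, apply the induction hypothesis, and average over the color of $g$:
$$\sum_{e\ne g}k_{e|g}\le\sum_{e\ne g}\gamma_{d(e)-\mathbf 1[e\sim g]}\;h_e. \tag{7}$$

Suppose some $g$ has no neighbors. Under $\mu$ its color is independent of the others, so (4) gives $k_e\le k_{e|g}$ for all $e\ne g$. Also $(\nu P_g)_g=\mu_g$, so (3) gives $k_g\le h_g=\gamma_0h_g$. The claim follows from (7).

Otherwise $m\ge2$ and every $d(e)\ge1$. Insert (7) into (5). The coefficient of $h_e$ on the right, with $d=d(e)$, is
$$(m-1-d)\gamma_d+d\,\gamma_{d-1}+\lambda=(m-1-\theta)\gamma_d$$
by (6). Divide by $m-1-\theta>0$. $\blacksquare$

**Proof of Theorem 2.** We first check that $\gamma_d\le C$ for $d\le\alpha\beta$. Let $H_d=\sum_{j=1}^d1/j$. Since $\theta\le\frac12$, (6) gives $\gamma_d\le\exp(2\theta/d)(\gamma_{d-1}+\lambda/d)$. Hence
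$$\gamma_d\le(1+\lambda H_d)\exp(2\theta H_d).$$
For $1\le d\le\alpha\beta$ we have $H_d\le1+\log(\alpha\beta)\le\alpha+\log\beta\le2\log\beta$. So $\lambda H_d\le20R$. The function $(\log\beta)/\sqrt\beta$ is decreasing for $\beta\ge(40R)^2$, so
$$2\theta H_d\le\frac{80R\log\beta}{\sqrt\beta}\le4\log(40R).$$
Thus $\gamma_d\le(1+20R)(40R)^4\le C$.

Now induct on $m$, the case $m=0$ again being trivial. By Lemma 5, some edge $g$ has $k_g\le Ch_g$. Revealing $g$ and averaging the induction hypothesis gives
$$D(\nu\|\mu)-k_g\le C\sum_{e\ne g}h_e.$$
Add the two inequalities. $\blacksquare$

## 4. Proof of Corollary 3 and Theorem A

We first draw the standard consequences under the hypotheses of Theorem 2. If $f=\nu/\mu$, then $D(\nu\|\mu)=\operatorname{Ent}f$ and $h_e=\mathbb E[f\log(f/P_ef)]$. By homogeneity, it suffices to consider such $f$ when bounding $\rho$ and $\kappa$ from below.

**Spectral gap.** Theorem 1 gives $\operatorname{gap}\ge(1-4/\beta)/m$.

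**Modified log-Sobolev constant.** By Jensen's inequality, $\log P_ef\ge P_e\log f$. So $h_e\le\langle f,Q_e\log f\rangle$, and Theorem 2 gives $\rho\ge1/(Cm)$.

**Standard log-Sobolev constant.** The uniform distribution on $a\ge2$ points satisfies
$$\operatorname{Ent}f\le\frac{a\log(a-1)}{a-2}\operatorname{Var}\sqrt f,$$
where the constant is read as $2$ when $a=2$ [DS, Theorem A.1]. This constant is at most $3\log a$. Applying the inequality conditionally on $\sigma_{-e}$ gives $h_e\le3\log q\,\|Q_e\sqrt f\|^2$. Hence $\kappa\ge1/(3Cm\log q)$.

For the upper bound, take $e$ with $|L(e)|=q$ and $c\in L(e)$ with $p=\mu_e(c)\le1/q$. Greedy coloring shows $p>0$. The indicator $f$ of $\{\sigma_e=c\}$ has $\operatorname{Ent}f=p\log(1/p)$ and $\mathcal E(\sqrt f,\sqrt f)\le p/m$. So $\kappa\le1/(m\log q)$. This bound does not use (H).

**Mixing time.** By convexity, the chain rule and Theorem 2,
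$$D(\nu P\|\mu)\le\frac1m\sum_eD(\nu P_e\|\mu)=D(\nu\|\mu)-\frac1m\sum_eh_e\le\Big(1-\frac1{Cm}\Big)D(\nu\|\mu).$$

With probability at least $7/8$, the first $\lceil m\log(8m)\rceil$ steps update every edge. Condition on any such sequence of updated edges. To end at a given coloring $\tau$, the last update of each $e$ must choose $\tau_e$. This has probability at most $\prod_e1/b_e$, whereas $\mu(\tau)\ge\prod_e1/|L(e)|$. So the relative entropy at this point is at most $m\log(1+\alpha)$.

After $O_\alpha(m\log(2m))$ further steps it is at most $1/32$. By Pinsker's inequality, the conditional law is then within total variation distance $1/8$ of $\mu$. Removing the conditioning costs at most $1/8$. Hence $t_{\rm mix}=O_\alpha(m\log(2m))$.

**Choice of parameters.** If all $b_e\ge\max(\Delta,10^6)$, take $\beta=\max(\Delta,10^6)$ and $\alpha=2$. Then $R=3\exp(2)<25$, so $(40R)^2<10^6\le\beta$. Also $d(e)\le2\Delta-2\le2(\beta-1)$. So Theorem 2 applies and all constants are absolute.

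If all $b_e\ge\delta\Delta$, take $\beta=\delta\Delta$ and $\alpha=4/\delta$. The hypotheses of Theorem 2 hold once $\delta\Delta\ge(40R)^2$.

Finally, the hypotheses of Theorem A give $b_e\ge\Delta$ and $\Delta\ge15000\log^2\Delta$. If $\Delta\ge2$, the last inequality gives first $\Delta>7000$ and then $\Delta>10^6$, so the first choice of parameters applies. If $\Delta=1$, then $\mu$ is a product measure. Classical tensorization gives $\operatorname{gap}=1/m$ and the conclusion of Theorem 2 with $C=1$, and the deductions above for $\rho$, $\kappa$ and $t_{\rm mix}$ apply unchanged.

This proves Corollary 3, and with it Theorem A. $\blacksquare$
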